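\documentclass[reqno,oneside,a4paper,12pt]{amsart}

\usepackage{amssymb}
\usepackage{a4wide}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{prop}[lem]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem*{notation}{Notation}
\newtheorem{rem}[lem]{Remark}

\newcommand{\G}{\Gamma}
\renewcommand{\O}{\Omega}
\newcommand{\e}{\epsilon}
\newcommand{\bc}{\mathbb{C}}
\newcommand{\bn}{\mathbb{N}}
\newcommand{\bq}{\mathbb{Q}}
\newcommand{\br}{\mathbb{R}}
\newcommand{\bz}{\mathbb{Z}}
\newcommand{\be}{\mathbb{E}}
\newcommand{\bp}{\mathbb{P}}
\newcommand{\ce}{\mathcal{E}}
\newcommand{\cx}{\mathcal{X}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rank}{rank}

\numberwithin{equation}{section}

\begin{document}

\title[Multiplicity Bounds in Higher Rank]{Power Saving Multiplicity
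Bounds for Arbitrary Cocompact Lattices in Higher Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Sarnak and Xue conjectured that the multiplicity of a nontempered
representation in $L^2(\G\backslash G)$ is at most a specific power,
less than one, of the covolume of $\G$. Bounds of this shape have
been proved for congruence subgroups. For arbitrary lattices in a
higher rank simple group no power saving was known. In this paper we
obtain one, with an explicit exponent, for all cocompact lattices in
a simple group of rank at least three, or of relative type $A_2$, over
a local field of characteristic zero. In particular, the Betti numbers
outside the tempered range of all closed manifolds modelled on the
corresponding symmetric spaces are $O(\vol^{1-\delta})$.
\end{abstract}

\maketitle

\section*{Introduction}

Let $G$ be a simple group over a local field, and let $\G$ be a
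cocompact lattice in $G$ of covolume~$V$. For an irreducible unitary
representation $\pi$ of $G$, write $m(\pi,\G)$ for its multiplicity
in $L^2(\G\backslash G)$. Write $p(\pi)$ for the infimum of those
$p\geq2$ for which the $K$-finite matrix coefficients of $\pi$ lie in
$L^p(G)$, where $K$ is a maximal compact subgroup. Thus $\pi$ is
\textit{nontempered} when $p(\pi)>2$. We are concerned with estimates
of the form
\begin{align}\label{eq:SX}
m(\pi,\G)\leq C_{\pi,\e}\,V^{1-\kappa(1-2/p(\pi))+\e},
\end{align}
where $\kappa>0$. Sarnak and Xue \cite{SX} conjectured that
$\kappa=1$ is admissible for congruence subgroups of a fixed
arithmetic lattice.

The case $G=\mathrm{SL}_2(\bq_p)$ shows what is involved. A torsion
free lattice gives a finite regular graph, and nontempered spherical
representations correspond to adjacency eigenvalues outside the
spectrum of the covering tree. Pick a non-backtracking path of length
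$t$ at random, and let $N$ be the number of such paths with the same
two endpoints. Each nontempered eigenvalue contributes an
exponentially growing term to the averages $\be N$. So (\ref{eq:SX})
follows if $\be N\leq V^{\e}$ for as long as a ball of radius $t$ in
the tree has at most $V^{\kappa}$ vertices. In rank one this needs an
assumption on $\G$: in large cyclic covers of a fixed graph, a
positive proportion of the eigenvalues are nontempered.

The usual assumption is a congruence condition. Sarnak and Xue proved
their conjecture for principal congruence subgroups in
$\mathrm{SL}_2(\br)$ and $\mathrm{SL}_2(\bc)$. Its spherical form is
known for principal congruence subgroups of $\mathrm{SL}_n(\bz)$ by
work of Assing, Blomer and Nelson \cite{AB,ABN}, and families of
quaternionic lattices are treated in \cite{FHMM}. For all congruence
subgroups of a fixed arithmetic lattice, a power saving follows from
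\cite{7s} or \cite{FL}. Golubev and Kamber \cite{GK} put it in the
form (\ref{eq:SX}), with $\kappa$ depending on the fixed lattice.

When $G$ has higher rank one expects that no assumption is needed.
However the congruence subgroup problem is open for many cocompact
lattices, and there are infinitely many commensurability classes to
consider. Using the Stuck--Zimmer theorem, Ab\'ert et al.\ \cite{7s}
showed that $m(\pi,\G)=o(V)$ for nontempered $\pi$ along uniformly
discrete sequences (see also \cite{ABBG,FHR}). Their argument gives no
rate. Very recently Gekhtman, Machado, Solan and Yifrach
\cite{GMSY1,GMSY2} made the underlying Benjamini--Schramm convergence
effective for all lattices, at scales given by iterated logarithms
of~$V$. A power saving requires information at the scale $\log V$.

We prove that (\ref{eq:SX}) holds for \textit{all} cocompact lattices
in $G$, provided that the field has characteristic zero and that $G$
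has rank at least three or relative type $A_2$. The exponent
$\kappa=\kappa(G)$ is read off from the root system. For example, it
is $1/(2n-3)$ for $\mathrm{SL}_n$. Over a non-archimedean field the
same bound holds for the total multiplicity of all representations of
a given level with $p(\pi)\geq p$. Over $\br$ and $\bc$ it follows
that $b_j(M)\leq C\vol(M)^{1-\delta}$ for every closed manifold $M$
modelled on the symmetric space of $G$, in each degree $j$ to which
tempered representations do not contribute. We do not reach
$\kappa=1$, and the relative types $B_2$, $BC_2$ and $G_2$ are not
covered.

The paper is arranged as follows. Section~\ref{section:1} sets up
higher rank versions of the path count $N$, proves some mass transport
inequalities for them, and recalls the Nevo--Zimmer theorem. In
Section~\ref{section:2} we show that $N\leq V^{\e}$ with probability
bounded away from zero. This is where the Nevo--Zimmer theorem enters.
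The idea of applying it to limits of random walks on quotients of $G$
is due to Fr\k{a}czyk and Gelander \cite{FG}. In
Section~\ref{section:3} we pass from this probability estimate to a
bound on $\be N$ in singular directions. A rank one subgroup commuting
with such a direction would spread a rare large value of $N$ over
almost the whole quotient. Section~\ref{section:4} contains the main
results, Theorem~\ref{thm:main} and Corollary~\ref{cor:betti}.
Arithmeticity is used only in Appendix~\ref{appendix:1}, for a weak
lower bound on injectivity radii.

\section{Simple Groups, Lattices and Return Sets}\label{section:1}

\subsection{The Group}
Let $k$ be a local field of characteristic zero. Let $\mathbf{G}$ be
a connected, simply connected, absolutely almost simple $k$-group of
$k$-rank $r\geq2$ and dimension $d$, and let $G=\mathbf{G}(k)$. We use
\cite[Chapter~I]{Mar} as a general reference. Fix a maximal split
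torus $\mathbf{S}$ and simple relative roots $\alpha_i$,
$i\in I=\{1,\ldots,r\}$. For $J\subset I$ let $P_J=L_JU_J$ be the
standard parabolic subgroup whose Levi factor $L_J$ has simple roots
$\alpha_j$, $j\in J$, and let $P_J^-=L_JU_J^-$ be its opposite. We omit
the index $J=\emptyset$, and write $i$ for $\{i\}$. The maximal
parabolic subgroups are $Q_i=P_{I\setminus\{i\}}$.

Fix $\varpi\in k$ with $|\varpi|\geq2$, taking $\varpi=2$ if $k$ is
archimedean. Let $s_i$ be the value at $\varpi$ of a cocharacter of
$\mathbf{S}$ which is a positive multiple of the $i$th fundamental
coweight. The centraliser of $s_i$ is $L_{I\setminus\{i\}}$. For
$x\in\bz^r$ put $s^x=s_1^{x_1}\cdots s_r^{x_r}$. These elements form a
discrete, central, cocompact subgroup of $L$. We order $\bz^r$
coordinatewise, write $e_i$ for its standard basis, and put
$\one=e_1+\cdots+e_r$. Let $e^{\Delta(x)}$ be the factor by which
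$u\mapsto s^xus^{-x}$ scales Haar measure on $U$. By the Cartan
decomposition there is a compact symmetric set $B_0$ with
\begin{align}\label{eq:cartan}
G=\bigcup_{t\geq0}B_0s^tB_0,\qquad\textrm{and}\qquad
\vol(Bs^tB)\leq C_Be^{\Delta(t)}
\end{align}
for every compact $B\subset G$ and every $t\geq0$.

Choose a basis of the Lie algebra $\mathfrak{g}$ consisting of
$\mathbf{S}$-weight vectors. Write $|A|$ for the largest absolute
value of an entry of a matrix $A$, and put
$\|g\|=\max(|\Ad g|,|\Ad g^{-1}|)$. Then $\|gh\|\leq d\|g\|\|h\|$.
Each matrix position has a weight $\chi$, and conjugation by $s^x$
multiplies the entry in that position by $\chi(s^x)$. The nonzero
entries of elements of $U$ (respectively $P^-$) have weights which are
nonnegative (respectively nonpositive) combinations of simple roots.

\subsection{Lattices}
The letter $\G$ always denotes a cocompact lattice in $G$. We put
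$\O=\G\backslash G$ and $V=\vol(\O)$. Covolumes are bounded below, and
we scale Haar measure so that $V\geq3$. Write $\bp$ and $\be$ for
probability and expectation when $\xi$ is uniformly distributed
in~$\O$. The stabiliser $\G_\xi$ of $\xi$ is a conjugate of $\G$. Let
$\mathsf{R}$ be the regular representation on $L^2(\O)$.

The letters $c$ and $C$ denote positive constants which may change at
each occurrence. They never depend on $\G$, on $\xi$, or on the vectors
in $\bz^r$ under discussion. In Appendix~\ref{appendix:1} we check
that
\begin{align}\label{eq:discrete}
|\Ad\gamma-1|\geq c(\log V)^{-C}\qquad\textrm{for all noncentral
$\gamma\in\G_\xi$.}
\end{align}
Consequently, for each compact $B\subset G$,
\begin{align}\label{eq:local}
\#(\G_\xi\cap Bg)\leq C_B(\log V)^C\qquad\textrm{for all $g\in G$.}
\end{align}

\subsection{Return Sets}
Fix $J\subset I$. For $\xi\in\O$ define the \textit{return set}
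$$S_\xi=\{(p,u)\in P_J^-\times U_J\mid \xi p=\xi u\}.$$
If $\ell=(p,u)\in S_\xi$ we write $\xi\ell$ for the point $\xi p=\xi u$.
Multiplying in the direct product $P_J^-\times U_J$, we have
$S_{\xi\ell}=\ell^{-1}S_\xi$. For a subset $X$ of this group put
$N_\xi(X)=\#(S_\xi\cap X)$. Thus
$N_{\xi\ell}(X)=\#(S_\xi\cap\ell X)$. Since $(p,u)\mapsto pu^{-1}$ is
injective, we also have $N_\xi(D\times E)=\#(\G_\xi\cap DE^{-1})$.

\begin{defn}
For $T\geq2$ and $a,b\in\bz^r$ let
$$D^J_a(T)=\{p\in P_J^-:\|s^{-a}ps^a\|\leq T\},\qquad
E^J_b(T)=\{u\in U_J:\|s^{-b}us^b\|\leq T\}.$$
We call $W^J_T(a,b)=D^J_a(T)\times E^J_b(T)$ a \textit{box of size
$T$}. When $J=\emptyset$ we write $N^T_\xi(a,b)=N_\xi(W_T(a,b))$. We
often omit $\xi$, and we omit $T$ when $T=2$.
\end{defn}

Boxes are compact symmetric neighbourhoods of the identity, and
$W^J_T(a,b)^2\subset W^J_{dT^2}(a,b)$. The box $W_T(a,b)$ grows when
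$a$ decreases or $b$ increases. Moreover
\begin{align}\label{eq:shift}
N^T_{\xi s^x}(a,b)=N^T_\xi(a+x,b+x),
\end{align}
so the law of $N^T(a,b)$ depends on $(a,b)$ only through $b-a$. One
should think of $N(a,b)$ as the number of flat segments of shape $b-a$
having the same endpoints as the segment from $\xi s^a$ to $\xi s^b$.

In the next three lemmas $X$ is a box, and $C$ depends only on its
size. The first is a form of the mass transport principle.

\begin{lem}\label{lem:mt}
For every measurable $F\geq0$ on $\O\times\O$,
$$\be\sum_{\ell\in S_\xi\cap X}F(\xi,\xi\ell)\leq
C\,\be\sum_{\ell\in S_\xi\cap X}F(\xi\ell,\xi).$$
\end{lem}

\begin{proof}
Give $P_J^-\times U_J$ its right Haar measure. By the formula for Haar
measure on the open cell $P_J^-U_J$, the map
$(\xi,p,u)\mapsto(\xi p,\xi u)$ is a local homeomorphism to
$\O\times\O$ which locally preserves measure. So the countable
equivalence relation formed by its fibres is measure preserving. The
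fibre through $(\xi,\ell_0)$ consists of the points
$(\xi\ell,\ell^{-1}\ell_0)$ with $\ell\in S_\xi$. Let $\chi$ be a
probability density on $P_J^-\times U_J$. Since $X=X^{-1}$, we obtain
$$\be\int\sum_{\ell\in S_\xi\cap X}F(\xi,\xi\ell)\chi(\ell_0)\,d\ell_0
=\be\int\sum_{\ell\in S_\xi\cap X}F(\xi\ell,\xi)\chi(\ell^{-1}\ell_0)\,d\ell_0.$$
Now $\ell\mapsto\int\chi(\ell^{-1}\ell_0)\,d\ell_0$ is a modular
character. It is invariant under conjugation, and so its maximum on $X$
depends only on the size of $X$.
\end{proof}

\begin{lem}\label{lem:doubling}
Suppose that $X$ is the union of sets $X_1,\ldots,X_m$ with
$X_j^{-1}X_j\subset Y$ for all $j$. Then for every measurable $F\geq0$
on $\O$,
$$\be\,\frac1{N_\xi(Y)}\sum_{\ell\in S_\xi\cap X}F(\xi\ell)\leq Cm\,\be F.$$
In particular $\be[N(X)/N(Y)]\leq Cm$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:mt} the left side is at most
$C\,\be\big[F(\xi)\sum_{\ell\in S_\xi\cap X}N_{\xi\ell}(Y)^{-1}\big]$.
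If $\ell\in S_\xi\cap X_j$ then $X_j\subset\ell Y$, and so
$N_{\xi\ell}(Y)\geq N_\xi(X_j)$. Hence each $X_j$ contributes at most
$1$ to the sum.
\end{proof}

The following lemma plays the role of the submodularity of entropy.

\begin{lem}\label{lem:submod}
If $Y$ is another box, then
$$\be\,\frac{N(X)N(Y)}{N(X^2\cap Y^2)\,N(X^2Y)}\leq C.$$
\end{lem}

\begin{proof}
Write $S=S_\xi$. By Lemma~\ref{lem:mt} it is enough to show that
$$\sum_{x\in S\cap X}\ \sum_{y\in S\cap xY}
\frac{1}{\#\big(S\cap x(X^2\cap Y^2)\big)\,\#(S\cap xX^2Y)}\leq1.$$
Each $y$ here lies in $S\cap XY$, and $XY\subset xX^2Y$. For a given
$y$, the element $x$ runs over $S\cap X\cap yY$. This set is contained
in $x(X^2\cap Y^2)$ for each of its elements $x$. So the terms with a
given $y$ add up to at most $1/\#(S\cap XY)$.
\end{proof}

\begin{notation}
Let $F$ and $F'$ be positive random variables depending on $\G$ and on
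some vectors in $\bz^r$. We write $F\preceq F'$ if
$\bp(F>KF')\to0$ as $K\to\infty$, uniformly in $\G$ and in these
vectors. This relation is transitive and compatible with products.
\end{notation}

\begin{cor}\label{cor:basic}
Fix $T\geq2$.
\begin{enumerate}
\item[(i)] $\be[N^T(a,b)/N(a,b)]\leq C$ and
$\be[N(a,b)/N(a+e_i,b)]\leq C$. In particular
$N^T(a,b)\preceq N(a,b)$.
\item[(ii)] If $a'\leq a$ and $b'\leq b$, then
$\displaystyle\frac{N(a',b')}{N(a,b')}\preceq\frac{N(a',b)}{N(a,b)}$.
\end{enumerate}
\end{cor}

\begin{proof}
After conjugating by $(s^a,s^b)$, the boxes in (i) no longer depend on
$a$ and $b$. So (i) follows from compactness and
Lemma~\ref{lem:doubling}. For (ii) apply Lemma~\ref{lem:submod} to
$X=W(a',b')$ and $Y=W(a,b)$. For a fixed $T$ we have
$X^2\cap Y^2\subset W_T(a,b')$ and $X^2Y\subset W_T(a',b)$, and we
conclude by~(i).
\end{proof}

\subsection{The Nevo--Zimmer Theorem}
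Let $\cx$ be a compact metrisable right $G$-space, and let $\lambda$ be
a $P$-invariant probability measure on $\cx$. Let $\psi$ be a positive
probability density on $G$. Let $(\phi,h)$ have law
$\lambda\times\psi$, and let $\nu$ be the law of $\phi h$.

\begin{thm}\label{thm:NZ}
There is a measurable partition
$\cx=\cx_0\cup\cx_1\cup\cdots\cup\cx_r$ such that
\begin{enumerate}
\item[(i)] the set $\cx_0$ and the measure $\nu|_{\cx_0}$ are
$G$-invariant, and
\item[(ii)] for each $i\in I$ there is a measurable map
$\pi_i:\cx_i\to Q_i\backslash G$ with $\pi_i(\phi h)=Q_ih$ almost
surely on the event $\phi h\in\cx_i$.
\end{enumerate}
\end{thm}

For ergodic $\nu$ this is due to Nevo and Zimmer \cite{NZ} when $k$ is
archimedean. For general $k$ it is \cite[Theorem~C]{BBH}, applied to the
map $L^\infty(\cx,\nu)\to L^\infty(P\backslash G)$ which sends $F$ to
the function $Pg\mapsto\int F(\phi g)\,d\lambda(\phi)$. The general
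case follows by disintegrating $\lambda$ over the $G$-invariant Borel
sets, which also gives the ergodic decomposition of $\nu$. No
measurable selection is needed here. A point belongs to $\cx_i$ if $i$
is the least index for which the conditional law of $Q_ih$, given that
$\phi h$ is that point, is a point mass, and it belongs to $\cx_0$ if
there is no such index.

\section{The Injectivity Theorem}\label{section:2}

In this section $J=\emptyset$. Fix $0<\e<1$. We consider vectors
$t\geq0$ with $\Delta(t)\leq(1-\e)\log V$, and we put
$$q=\big\lfloor\e\log V/(4\Delta(\one))\big\rfloor.$$
Constants may depend on $\e$. Unless stated otherwise, limits are taken
as $V\to\infty$, uniformly in $\G$ and $t$.

The plan is to show that a typical segment of shape $t$ can be
prolonged by $q$ steps, in at least one of the $r$ fundamental
directions, with almost no increase in $N$. We then slide the segment
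in such directions until all of its original returns have been lost.

\begin{lem}\label{lem:parabolic}
Choose $\xi\in\O$ and $v\in\{1,\ldots,2q\}^r$ uniformly and
independently. Then choose $(p,u)$ uniformly in $S_\xi\cap W(-v,t)$,
and put $g=s^vps^{-v}\in D_0$. If $B\subset G$ is compact and disjoint
from $Q_1\cup\cdots\cup Q_r$, then the probability that $g\in B$ tends
to~$0$.
\end{lem}

\begin{proof}
Consider a sequence of pairs $(\G,t)$ with $V\to\infty$. It suffices to
find a subsequence along which the law of $g$ converges to a measure
carried by $\bigcup_iQ_i$.

\textit{Step 1: a $P$-invariant measure.}
Let $\mathcal{F}$ be a relatively compact Borel fundamental domain for
the subgroup $\{s^x\}$ in $L$. Choose $T_0$ so that
$E_0zE_0z^{-1}\subset E_0(T_0)$ for all $z\in\mathcal{F}$. Let $\theta$
be the law of $u_0zs^{-v}\in P$, where $u_0\in E_t(T_0)$,
$z\in\mathcal{F}$ and $v$ are uniform and independent.

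We claim that $\theta$ is asymptotically invariant, in total variation,
under right translation by each element of $P$. For elements of $L$
this holds because $zs^{-v}$ is uniform on a F\o lner set of $L$. Right
translation by $n\in U$ multiplies $s^{-t}u_0s^t$, which is uniform on
$E_0(T_0)$, by $zs^{-t-v}ns^{t+v}z^{-1}$. This element tends to $1$ in
probability since $\min_iv_i\to\infty$ in probability. The claim
follows.

Let $l(h)$ be the distance by which $h\in G$ moves a fixed point of the
symmetric space or building of $G$. Let $\psi$ be a probability density
proportional to $e^{-\tau l}$, with $\tau$ large. For $\zeta\in\O$ let
$f_\zeta$ be the density, with respect to $\vol$, of the point
$\zeta\beta h$, where $(\beta,h)$ has law $\theta\times\psi$. That is,
$$f_\zeta(y)=\int\sum_{h:\,\zeta\beta h=y}\psi(h)\,d\theta(\beta).$$
By the triangle inequality, the function
$\phi_{\zeta,y}(h)=f_\zeta(yh)/f_\zeta(y)$ belongs to
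$$\cx=\{\phi:G\to(0,\infty)\mid\phi(1)=1\textrm{ and }
\phi(h')\leq e^{\tau l(h^{-1}h')}\phi(h)\textrm{ for all }h,h'\}.$$
With locally uniform convergence and the action
$(\phi h)(h')=\phi(hh')/\phi(h)$, this is a compact metrisable right
$G$-space. We have $\phi_{\zeta,yh}=\phi_{\zeta,y}h$.

Let $(\zeta,\beta,h)$ have law $\bp\times\theta\times\psi$. Along a
subsequence, the law of $\phi_{\zeta,\zeta\beta}$ converges to a measure
$\lambda$, which is $P$-invariant by the claim. The law of
$\phi_{\zeta,\zeta\beta h}$ then converges to the measure $\nu$ of
Theorem~\ref{thm:NZ}. For $F\in C(\cx)$ and $h\in G$ we have
\begin{align}\label{eq:RN}
\int F(\phi h)\phi(h)\,d\nu(\phi)=\int F\,d\nu,
\end{align}
because before passing to the limit this is the change of variable
$y\mapsto yh$ in $\O$.

\textit{Step 2: there is no invariant part.}
We show that $\nu(\cx_0)=0$. By (\ref{eq:RN}), almost every
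$\phi\in\cx_0$ is the constant function $1$. So we must show that
$\nu(\{1\})=0$.

If $h$ lies in a compact set $B'$, then $\zeta\beta h$ lies in
$\bigcup_v\zeta s^tE_0(T_0)\mathcal{F}s^{-t-v}B'$. By (\ref{eq:cartan})
this set has volume at most
$C_{B'}q^re^{\Delta(t+2q\one)}\leq C_{B'}q^rV^{1-\e/2}$. Applying the
Cauchy--Schwarz inequality on this set and on its complement gives
$$V^{-1/2}\int_\O f_\zeta^{1/2}\leq o(1)+\psi(G\setminus B')^{1/2}.$$
Since $B'$ is arbitrary, the left side tends to $0$, uniformly in
$\zeta$.

Since $G$ has property (T), there is a compactly supported probability
measure $\mu$ on $G$ which acts with norm at most $\frac12$ in every
unitary representation without invariant vectors (see \cite{BHV}). Let
$F:\cx\to[0,1]$ be continuous, and put
$F_\zeta(y)=F(\phi_{\zeta,y})f_\zeta(y)^{1/2}$. We have just seen that
the projection of $F_\zeta$ onto the constants has norm $o(1)$. Hence
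$\langle\mathsf{R}(\mu)F_\zeta,F_\zeta\rangle\leq\frac12\|F_\zeta\|_2^2+o(1)$.
Averaging over $\zeta$ and taking the limit, we find
$$\iint F(\phi)F(\phi h)\phi(h)^{1/2}\,d\mu(h)\,d\nu(\phi)
\leq\frac12\int F^2\,d\nu.$$
Letting $F$ decrease to the indicator of the fixed point $1$ gives
$\nu(\{1\})\leq\frac12\nu(\{1\})$, as required.

\textit{Step 3: a coupling.}
Return to the variables in the statement, and put $\xi'=\xi p=\xi u$.
By Lemma~\ref{lem:doubling} with $X=Y=W(-v,t)$, the conditional law of
$\xi'$ given $v$ is at most $C\bp$. Independently choose $u_0\in E_t$
and $z\in\mathcal{F}$ uniformly, and $h$ with law $\psi$. Define
$$\zeta=\xi(u_0z)^{-1},\quad u_0'=u_0zuz^{-1},\quad
\beta=u_0zs^{-v},\quad\beta'=u_0'zs^{-v},\quad h'=g^{-1}h.$$
Then $\zeta\beta=\xi s^{-v}$ and $\zeta\beta'=\xi's^{-v}=\zeta\beta g$.
Therefore $\zeta\beta h=\zeta\beta'h'$ and $g=hh'^{-1}$.

The law of $(\zeta,\beta,h)$ is at most $C\,\bp\times\theta\times\psi$.
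The same is true of $(\zeta,\beta',h')$. Indeed, given $(\xi,v,p,u,z)$,
the variables $u_0'$ and $h'$ are independent. The first is uniform on
a translate of $E_t$ inside $E_t(T_0)$, and the second has density at
most $C\psi$ because $g\in D_0$. So the law of $(\xi',v,z,u_0',h')$ is
at most a constant times the product of $\bp$, three uniform laws,
and~$\psi$. It remains to note that $\zeta=\xi'(u_0'z)^{-1}$.

Along a further subsequence
$(\phi_{\zeta,\zeta\beta},h,\phi_{\zeta,\zeta\beta'},h')$ converges in
law, to $(\phi,h,\phi',h')$ say. In the limit $\phi h=\phi'h'$, and both
$(\phi,h)$ and $(\phi',h')$ have laws at most $C\lambda\times\psi$. By
Theorem~\ref{thm:NZ} and Step~2, almost surely $Q_ih=Q_ih'$ for
some~$i$. This says that $hh'^{-1}\in Q_i$.
\end{proof}

Let $\varrho_i:P_i^-\to L_i$ be the projection with kernel $U_i^-$. The
next lemma is in the spirit of Marstrand's projection theorem. It says
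that a return which is far from $Q_i$ is almost always visible in the
root group of $-\alpha_i$. For $T\geq2$ and $R,R'\in\bn$ put
$$\ce_{R'}=\{p\in D_0(T)\mid\|s_i^{-R}ps_i^R\|\geq2T\textrm{ and }
\varrho_i(p)\in D_{R'e_i}(T)\}.$$

\begin{lem}\label{lem:projection}
Fix $i$, $T$ and $R$. As $R'\to\infty$, the ratio
$N(\ce_{R'}\times E_b(T))/N(0,b)$ tends to $0$ in probability, uniformly
in $\G$ and in $b\geq0$.
\end{lem}

\begin{proof}
The compact sets $\ce_{R'}$ decrease, and their intersection $\ce$ is
contained in $U_i^-L$. They are disjoint from $Q_i$, because
$P^-\cap Q_i$ commutes with $s_i$.

We first show that if $g\notin Q_i$, then
$\{n\in U\mid n^{-1}g\in U_i^-P\}$ is a null set. Let $w_i\in L_i$
represent the $i$th simple reflection. The Bruhat cell $PgP=UgP$ belongs
to a Weyl group element whose reduced expressions involve this
reflection. So $w_i$ lies in the closure of $UgP$ (see
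\cite[\S3]{BT}). Hence the Zariski open condition $n^{-1}g\in w_iU^-P$
holds for some $n\in U$, and therefore for almost all $n$. On the other
hand $U_i^-P$ is disjoint from $w_iU^-P$, since $w_i$ normalises $U_i^-$
and $U^-w_i^{-1}P$ is disjoint from $U^-P$.

The cell $P^-U$ is open, and $E_0\subset E_b$. So there are $T'$, $T''$
and a compact neighbourhood $O$ of $1$ in $U$, independent of $b$, such
that for all $n\in O$,
$$nD_0(T)E_b(T)n^{-1}\subset D_0(T')E_b(T')\quad\textrm{and}\quad
n^{-1}D_0(T')E_b(T')n\subset D_0(T'')E_b(T'').$$
Let $\eta(R')$ be the supremum, over $g\in G$, of the proportion of
$n\in O$ with $n^{-1}g\in\ce_{R'}P$. We claim that $\eta(R')\to0$.
Otherwise there are $g_{R'}\in O\ce_{R'}$ for which this proportion
stays bounded below along a subsequence. Let $g\in O\ce$ be a limit
point. By Fatou's lemma, $n^{-1}g\in\ce P$ for a set of $n$ of positive
measure. Since $g\notin Q_i$, this contradicts the previous paragraph.

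Now $\G_{\xi n}=n^{-1}\G_\xi n$. By the first inclusion, the average of
$N_{\xi n}(\ce_{R'}\times E_b(T))$ over $n\in O$ is at most
$\eta(R')N^{T'}_\xi(0,b)$. By the second,
$N^{T'}_\xi(0,b)\leq N^{T''}_{\xi n}(0,b)$. Since $\xi n$ is uniformly
distributed,
$$\be\big[N(\ce_{R'}\times E_b(T))/N^{T''}(0,b)\big]\leq\eta(R'),$$
and the lemma follows from Corollary~\ref{cor:basic}(i).
\end{proof}

\begin{lem}\label{lem:free}
We have
$\displaystyle\be\,\min_{i\in I}\,\log\frac{N(-qe_i,t)}{N(0,t)}=o(\log V)$.
\end{lem}

\begin{proof}
Let $v$ be as in Lemma~\ref{lem:parabolic}. We first prove the following
claim. For each $\eta>0$ there is $K\geq1$ such that, for every fixed
$R\in\bn$ and all large $V$, with probability at least $1-\eta$ we have
\begin{align}\label{eq:claim}
N(-v_ie_i,t)\leq K\,N(-v_ie_i+Re_i,t)\qquad\textrm{for some $i\in I$.}
\end{align}
The point is that $K$ does not depend on $R$.

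Let $R'\in\bn$, and put $Y_i=W_3(-v+R'e_i,t)$. The set of $g\in D_0$ with
$\|s_i^{-R'}gs_i^{R'}\|\geq3$ for all $i$ is compact and disjoint from
$\bigcup_iQ_i$. So by Lemma~\ref{lem:parabolic}, for fixed $R'$ and with
probability tending to $1$, at least half of $S_\xi\cap W(-v,t)$ lies in
$\bigcup_iY_i$. In that case
\begin{align}\label{eq:outer}
N(-v,t)\leq2r\,N(Y_i)\qquad\textrm{for some $i\in I$.}
\end{align}

Fix $i$ and $v$, and put $a=-v_ie_i$ and $X=W_3(a,t)$. Both $X$ and $Y_i$
lie in $W_3(-v,t)$. Lemma~\ref{lem:submod} and
Corollary~\ref{cor:basic}(i) give
\begin{align}\label{eq:inner}
N(a,t)\,N(Y_i)\preceq N(X^2\cap Y_i^2)\,N(-v,t),
\end{align}
uniformly in $R'$ as well as in the other parameters. Let $T=9d$. If
$(p,u)\in X^2\cap Y_i^2$, then $p'=s^{-a}ps^a$ lies in
$D_0(T)\cap D_y(T)$, where $y=-v-a+R'e_i$ has $y_i=R'$. Now
$\varrho_i(p')$ is the limit of $s^xp's^{-x}$, where $x_i=0$ and the
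other coordinates of $x$ tend to $+\infty$. Thus
$\varrho_i(p')\in D_{R'e_i}(T)$. So $p'$ lies in $D_{Re_i}(2T)$ or in
$\ce_{R'}$, and
$$N_\xi(X^2\cap Y_i^2)\leq N_\xi^{2T}(a+Re_i,t)+Z_i,\quad\textrm{where}\quad
Z_i=N_{\xi s^a}\big(\ce_{R'}\times E_{t-a}(T)\big).$$
Combine this with (\ref{eq:inner}) and Corollary~\ref{cor:basic}(i). We
obtain $K$, independent of $R$ and $R'$, such that outside an event of
probability $\eta/3$, each index $i$ satisfying (\ref{eq:outer}) also
satisfies
$$N(-v_ie_i,t)\leq\tfrac12K\big(N(-v_ie_i+Re_i,t)+Z_i\big).$$
Given $R$, use Lemma~\ref{lem:projection} and (\ref{eq:shift}) to choose
$R'$ so that $KZ_i\leq N(-v_ie_i,t)$ for all $i$, outside an event of
probability $\eta/3$. Finally take $V$ so large that (\ref{eq:outer})
fails with probability at most $\eta/3$. This proves the claim.

Put $F_i(j)=\log N(-je_i,t)$, a nondecreasing function of $j\in\bz$, and
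let $H_{i,j}=F_i(j)-F_i(j-R)$. By Corollary~\ref{cor:basic}(i) the unit
increments of $F_i$ have bounded exponential moments, and so
$\be H_{i,j}^2\leq CR^2$. Let $\delta_i=\delta_i(\xi)$ be the proportion
of $j\in\{1,\ldots,2q\}$ with $H_{i,j}>\log K$. The coordinates of $v$
are independent, so (\ref{eq:claim}) says that
$\be[\delta_1\cdots\delta_r]\leq\eta$. Hence
$\be\min_i\delta_i\leq\eta^{1/r}$. When $q\geq R$ we have, for each $i$,
$$\frac R{2q}\big(F_i(q)-F_i(0)\big)\leq\frac1{2q}\sum_{j=1}^{2q}H_{i,j}
\leq\log K+\delta_i^{1/2}\Big(\frac1{2q}\sum_{i'\in I}\sum_{j=1}^{2q}H_{i',j}^2\Big)^{1/2}.$$
Take the index $i$ minimising $\delta_i$, and apply the Cauchy--Schwarz
inequality. This gives
$$\limsup_{V\to\infty}\ \frac1{2q}\,\be\min_i\big(F_i(q)-F_i(0)\big)
\leq\frac{\log K}R+C\eta^{1/(2r)}.$$
Now let $R\to\infty$, and then $\eta\to0$.
\end{proof}

\begin{lem}\label{lem:vanishing}
There is $m\in\bn$, depending only on $G$ and $\e$, with the following
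property. If $b\leq t-mqe_i$ for some $i$, then the probability that
$\G_\xi\cap D_0E_b$ contains a noncentral element tends to $0$,
uniformly in $b$.
\end{lem}

\begin{proof}
For a matrix $A$, let $\Pi(A)$ be obtained by keeping only those entries
whose weight has positive $\alpha_i$-coefficient. If $p\in P^-$ then
$\Pi((\Ad p)A)=\Pi((\Ad p)\Pi(A))$. Since the coordinates of $t$ are
$O(\log V)$, there is $C_1$, independent of $m$, such that
\begin{align}\label{eq:thin}
\|\gamma\|\leq V^{C_1}\quad\textrm{and}\quad
|\Pi(\Ad\gamma)|\leq V^{C_1}2^{-mq}\qquad\textrm{for all $\gamma\in D_0E_b$.}
\end{align}

Let $x\mapsto g_x$ be a polynomial map from some $k^n$ to $G$ with
Zariski dense image. For instance, take a long alternating product of
elements of $U$ and $U^-$. The polynomial
$F_A(x)=\Pi\big((\Ad g_x)^{-1}A\Ad g_x\big)$ has bounded degree and
depends linearly on $A$. The matrices with $F_A=0$ form a $G$-module in
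which the $i$th fundamental coweight has no positive weights. These
weights sum to zero, so they all vanish. As $\mathbf{G}$ is almost
simple, the module is trivial, and so it consists of scalars by Schur's
lemma. Hence the supremum of $|F_A|$ on the unit ball is at least $c$
times the distance from $A$ to the scalars.

Let $\gamma\in\G_\xi$ be noncentral. Since $\Ad\gamma$ has the eigenvalue
$1$, (\ref{eq:discrete}) shows that its distance from the scalars is at
least $cV^{-1}$. We now use the Remez inequality: for polynomials $F$ of
bounded degree, the part of the unit ball where $|F|\leq\eta\sup|F|$ has
measure at most $C\eta^{c}$ (see \cite{KT} for general local fields). By
(\ref{eq:thin}), the proportion of $x$ in the unit ball with
$g_x^{-1}\gamma g_x\in D_0E_b$ is at most $C(V^{C_1+1}2^{-mq})^{c}$.
This proportion is zero unless $\|\gamma\|\leq CV^{C_1}$, and by
(\ref{eq:local}) there are at most $V^{C_2}$ such $\gamma$, with $C_2$
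independent of $m$. Since $\xi g_x$ is uniformly distributed, the
probability in question is at most $CV^{C_2}(V^{C_1+1}2^{-mq})^{c}$.
This tends to $0$ if $m$ is large enough.
\end{proof}

We can now prove the injectivity theorem.

\begin{thm}\label{thm:inj}
Let $0<\e<1$ and $T\geq2$. There is $c>0$ such that, whenever $V$ is
sufficiently large, $t\geq0$ and $\Delta(t)\leq(1-\e)\log V$,
$$\bp\big(N^T(0,t)\leq V^\e\big)\geq c.$$
\end{thm}

\begin{proof}
Let $m$ be as in Lemma~\ref{lem:vanishing}. Put $n=rm$ and
$\eta=\e/(4n)$, and let
$\mathcal{A}=\{-qx\mid x\in\{0,\ldots,n\}^r\}$. This set has bounded
cardinality. By Lemma~\ref{lem:free} with (\ref{eq:shift}),
Corollary~\ref{cor:basic}(ii), and Lemma~\ref{lem:vanishing}, the
following all hold with probability tending to $1$.
\begin{enumerate}
\item[(i)] For each $a\in\mathcal{A}$ there is $i\in I$ with
$N(a-qe_i,a+t)\leq V^\eta N(a,a+t)$.
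\item[(ii)] For all $a,a^*\in\mathcal{A}$ with $a^*\leq a$, and all $i$,
$$\frac{N(a-qe_i,a^*+t)}{N(a,a^*+t)}\leq V^\eta\,\frac{N(a-qe_i,a+t)}{N(a,a+t)}.$$
\item[(iii)] If $a^*\in\mathcal{A}$ has a coordinate which is at most
$-mq$, then $N(0,a^*+t)$ is at most the order of the centre of $G$.
\end{enumerate}
On this event put $a_0=0$, and let $a_{j+1}=a_j-qe_i$, with $i$ given by
(i) at $a_j$. The point $a^*=a_n$ satisfies the hypothesis of (iii). By
(i) and (ii),
$$N(a^*,a^*+t)=N(0,a^*+t)\prod_{j=0}^{n-1}\frac{N(a_{j+1},a^*+t)}{N(a_j,a^*+t)}
\leq CV^{2n\eta}=CV^{\e/2}.$$
Hence, by Corollary~\ref{cor:basic}(i), with probability tending to $1$
some $a\in\mathcal{A}$ has $N^T(a,a+t)\leq V^\e$. Each $N^T(a,a+t)$ has
the law of $N^T(0,t)$, and so we may take $c=\frac12(n+1)^{-r}$.
\end{proof}

\section{The Counting Theorem}\label{section:3}

Theorem~\ref{thm:inj} alone says nothing about $\be N$, which might be
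dominated by a small set on which $N$ is large. We now exclude this in
singular directions.

\begin{defn}\label{defn:good}
Call $i\in I$ \textit{good} if there is $i'\in I$ such that the roots in
the span of $\alpha_i$ and $\alpha_{i'}$ form a system of type $A_2$. In
this case let $m_i$ be the multiplicity of $\alpha_i$, let $n_i$ be the
coefficient of $\alpha_i$ in the sum of the positive roots (counted with
multiplicity), and put
$$\kappa_i=\frac{m_i}{2n_i-m_i}.$$
\end{defn}

Since $\alpha_i+\alpha_{i'}$ has multiplicity $m_i$, we have
$\kappa_i\leq\frac13$. For the rest of this section fix a good index $i$.

Let $H\subset L_i$ be the rank one simple group generated by the root
groups of $\pm\alpha_i$, and let $K_H$ be a special maximal compact
subgroup of $H$. Let $h\in H$ be a positive power of
$\alpha_i^\vee(\varpi)$ which has the form $s^x$. Then $x=x_ie_i-w$,
where $x_i>0$, $w\geq0$ and $w_i=0$. Since $h$ preserves Haar measure on
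$U_i$, the number $e^{\Delta(x)}$ is the factor by which $h$ scales Haar
measure on the root group of $\alpha_i$. It follows that
$\Delta(x_ie_i)/\Delta(x)=n_i/m_i$, and so
\begin{align}\label{eq:room}
2\Delta(w)=(\kappa_i^{-1}-1)\Delta(x).
\end{align}
For $j\in\bn$ let $\sigma_j$ be the bi-$K_H$-invariant probability
measure on $K_Hh^jK_H$. The argument for the following lemma goes back
to Howe \cite{Howe} (see also \cite{Oh}).

\begin{lem}\label{lem:tempered}
On the orthogonal complement of the constants in $L^2(\O)$, the operator
$\mathsf{R}(\sigma_j)$ has norm at most $C(1+j)e^{-j\Delta(x)/2}$.
\end{lem}

\begin{proof}
The root groups of $\alpha_{i'}$ and $\alpha_i+\alpha_{i'}$ generate a
vector group $A$, on which $H$ acts linearly. By Moore's ergodicity
theorem, the only $A$-invariant functions on $\O$ are the constants. The
orbits of $H$ on the dual of $A$ are locally closed. So by Mackey theory,
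our representation of $H$ is a direct integral of representations induced
from stabilisers of nonzero points of this dual.

The weights of $\alpha_i^\vee$ on $A$ are $\pm1$. Hence these stabilisers
are algebraic groups containing no nontrivial split torus, and so they
are amenable. Thus the representation of $H$ is tempered. The norm of
$\sigma_j$ is therefore at most the value at $h^j$ of the Harish-Chandra
spherical function of $H$ (see \cite{CHH}), which satisfies the stated
bound.
\end{proof}

Let $t\geq0$ with $t_i=0$, so that $s^t$ commutes with $L_i$. We take
$J=\{i\}$ and write $X_T=W^{\{i\}}_T(0,t)$. Counts of subsets of
$P_i^-\times U_i$ refer to this $J$, while $N^T(a,b)$ keeps its meaning
from Section~\ref{section:2}.

\begin{lem}\label{lem:move}
For each $T$ there are $T'$ and $C$ with the following property. For
every $j\in\bn$ and $g\in K_Hh^jK_H$ there is a set
$Y\subset P_i^-\times U_i$ such that
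\begin{enumerate}
\item[(i)] $X_T$ is a union of at most $Ce^{j\Delta(x)}$ sets $X'$ with
$X'^{-1}X'\subset Y$, and
\item[(ii)] $N_\xi(Y)\leq N^{T'}_{\xi g}(-jw,t+jw)$ for all $\xi\in\O$.
\end{enumerate}
\end{lem}

\begin{proof}
The set $O=(D_0\cap L_i)(E_0\cap L_i)$ is a neighbourhood of $1$ in
$L_i$. Define
$$Y=\{(p,u)\in X_T^2\mid g^{-1}\varrho_i(p)g\in O\}.$$

(i) Let $O_1$ be a compact symmetric neighbourhood of $1$ in $L_i$,
invariant under conjugation by $K_H$, with $O_1^4\subset O$. In the
coordinates of the open cell of $L_i$, conjugation by $h$ contracts only
the root group of $-\alpha_i$. So $O_2=O_1\cap gO_1g^{-1}$ has Haar
measure at least $ce^{-j\Delta(x)}$ in $L_i$. By choosing a maximal
disjoint family of left translates of $O_2$, we can cover the compact set
$\varrho_i(D_0^{\{i\}}(T))$ by $Ce^{j\Delta(x)}$ left translates of
$O_2^2$. Take the sets $X'$ to be their preimages in $X_T$.

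(ii) Let $(p,u)\in S_\xi\cap Y$. Write $p=p_1\varrho_i(p)$ and
$u^{-1}=s^tu_1s^{-t}$, where $p_1\in U_i^-$ and $u_1\in U_i$ lie in
compact sets depending only on $T$. Then $\G_{\xi g}$ contains
\begin{align}\label{eq:three}
g^{-1}pu^{-1}g=(g^{-1}p_1g)\,\big(g^{-1}\varrho_i(p)g\big)\,(s^tg^{-1}u_1gs^{-t}).
\end{align}
The element $s^w$ commutes with $H$, and $hs^w=s_i^{x_i}$. So
$gs^{jw}\in K_Hs_i^{jx_i}K_H$. As $H$ normalises $U_i$, it follows that
$s^{-jw}g^{-1}u_1gs^{jw}$ stays bounded. Thus the third factor in
(\ref{eq:three}) lies in $E_{t+jw}(C)$. Since $h$ is conjugate to
$h^{-1}$ in $H$, the element $gs^{-jw}$ equals $s_i^{-jx_i}$ up to bounded
factors from $H$ on either side. In the same way, the first factor lies
in $D_{-jw}(C)$. The middle factor lies in
$D_0E_0\subset D_{-jw}E_{t+jw}$. Hence the product lies in
$D_{-jw}(T')E_{t+jw}(T')$ for a suitable $T'$. Distinct pairs $(p,u)$
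give distinct products.
\end{proof}

The covering number in Lemma~\ref{lem:move} is, up to a polynomial
factor, the inverse square of the norm in Lemma~\ref{lem:tempered}. This
balance produces the factor $M^{-1}$ in the next result.

\begin{prop}\label{prop:tail}
Let $\e>0$ and $T\geq2$. There is $C$ such that
$$\bp\big(N(X_T)\geq M\big)\leq CV^\e M^{-1}$$
whenever $M\geq1$, $t\geq0$, $t_i=0$ and
$\Delta(t)+(\kappa_i^{-1}-1)\log M\leq\log V$.
\end{prop}

\begin{proof}
We prove the bound with $3\e$ in place of $\e$. We may assume that
$\e<1$, that $V$ is large, and that $M\geq V^{2\e}$. Note that $M\leq V$.
Let $j\geq0$ be the largest integer with $e^{j\Delta(x)}\leq MV^{-2\e}$.
By (\ref{eq:room}) we have $\Delta(t+2jw)\leq(1-\e)\log V$. So by
Theorem~\ref{thm:inj} and (\ref{eq:shift}), the set
$$\mathcal{G}=\{\xi\in\O\mid N^{T'}_\xi(-jw,t+jw)\leq V^\e\}$$
has probability at least $c$, where $T'$ is as in Lemma~\ref{lem:move}.

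Let $\mathcal{B}_T=\{\xi\mid N_\xi(X_T)\geq M\}$ and
$\delta_T=\bp(\mathcal{B}_T)$. Let $\rho$ denote the bound in
Lemma~\ref{lem:tempered}, so that $\rho^2\leq CV^{3\e}M^{-1}$. That lemma
gives
\begin{align}\label{eq:lower}
\int\bp(\xi\in\mathcal{B}_T,\ \xi g\in\mathcal{G})\,d\sigma_j(g)
\geq c\,\delta_T-\rho\,\delta_T^{1/2}.
\end{align}

Now fix $g\in K_Hh^jK_H$, and let $Y$ be given by Lemma~\ref{lem:move}.
If $\xi g\in\mathcal{G}$ then $N_\xi(Y)\leq V^\e$. If
$\xi\in\mathcal{B}_T$, then $S_\xi\cap X_T$ has at least $M$ elements
$\ell$. Each of them satisfies $\xi\ell\in\mathcal{B}_{dT^2}$, because
$X_T\subset\ell X_T^2$. Apply Lemma~\ref{lem:doubling} with $F$ the
indicator of $\mathcal{B}_{dT^2}$. We obtain
$$MV^{-\e}\,\bp(\xi\in\mathcal{B}_T,\ \xi g\in\mathcal{G})
\leq Ce^{j\Delta(x)}\delta_{dT^2}\leq CMV^{-2\e}\delta_{dT^2}.$$
Together with (\ref{eq:lower}) this yields
$$\delta_T\leq C\rho^2+CV^{-\e}\delta_{dT^2},$$
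where $C$ depends on $T$ and $\e$. The number $\rho$ does not depend
on~$T$. Iterating $\lceil1/\e\rceil$ times gives
$\delta_T\leq C\rho^2+CV^{-1}\leq CV^{3\e}M^{-1}$.
\end{proof}

Summing the tail gives the counting theorem.

\begin{thm}\label{thm:count}
Let $i$ be good, $\e>0$ and $T\geq2$. There is $C$ such that
$$\be\,\#\big(\G_\xi\cap D_0^{\{i\}}(T)E_t^{\{i\}}(T)\big)\leq CV^\e$$
for every cocompact lattice $\G$, and every $t\geq0$ with $t_i=0$ and
$\Delta(t)\leq\kappa_i\log V$.
\end{thm}

\begin{proof}
The count in question is $N(X_T)$. Proposition~\ref{prop:tail} applies to
all $M\leq V^{\kappa_i}$. By (\ref{eq:cartan}), the set
$D_0^{\{i\}}(T)E_t^{\{i\}}(T)$ is covered by $Ce^{\Delta(t)}$ right
translates of a fixed compact set. So by (\ref{eq:local}) we always have
$N(X_T)\leq CV^{\kappa_i}(\log V)^C$. Therefore
$$\be N(X_T)=\sum_{M\geq1}\bp\big(N(X_T)\geq M\big)
\leq CV^{\e/2}\Big(\sum_{M\leq V^{\kappa_i}}M^{-1}+(\log V)^C\Big)\leq CV^\e.
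\qedhere$$
\end{proof}

\section{The Multiplicity Theorem}\label{section:4}

From now on suppose that $r\geq3$, or that the relative root system has
type $A_2$. The Dynkin diagram then has a simple edge, and so there are
at least two good indices. Let $\kappa=\kappa(G)$ be the second largest
of the numbers $\kappa_i$, listed with repetitions. Thus for each
$j\in I$ there is a good $i\neq j$ with $\kappa_i\geq\kappa$.

The passage from counting to multiplicities follows the method of Sarnak
and Xue \cite{SX}, as developed in higher rank in \cite{GK}. We give the
details because our count is available only in singular directions.

\begin{lem}\label{lem:HS}
Let $\e>0$ and let $B\subset G$ be compact. There is $C$ such that
$$\big\|\mathsf{R}(f_1)\mathsf{R}(s^t)\mathsf{R}(f_2)\big\|_{HS}^2
\leq CV^{1+\e}e^{-\Delta(t)}$$
whenever $f_1$ and $f_2$ are supported in $B$ and bounded by $1$, and
$t\geq0$ is a multiple of some $e_j$ with $\Delta(t)\leq\kappa\log V$.
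\end{lem}

\begin{proof}
Let $O$ be a small compact symmetric neighbourhood of $1$ in $G$.
Dominate $|f_1|$ by finitely many left translates of $1_O$, and $|f_2|$
by finitely many right translates. The translations contribute unitary
factors on the outside, and the Hilbert--Schmidt norm is the $L^2$ norm
of the kernel. So we may assume that $f_1=f_2=1_O$. Put $\chi=1_O*1_O$.
Unfolding, the square of the norm equals
$$V\,\be\sum_{\gamma\in\G_\xi}F(\gamma),\quad\textrm{where}\quad
F(\gamma)=\int_G\chi(g)\chi(s^{-t}g^{-1}\gamma s^t)\,dg.$$
The function $F$ is supported in $O^2s^tO^2s^{-t}$, and
$F\leq C\vol(O^4\cap s^tO^4s^{-t})\leq Ce^{-\Delta(t)}$.

Choose a good $i\neq j$ with $\kappa_i\geq\kappa$. Conjugation by $s^t$
does not expand $P_i^-$ and does not contract $U_i$. Hence, if $O$ is
small enough, writing elements in the open cell $P_i^-U_i$ shows that
$O^2s^tO^2s^{-t}\subset D_0^{\{i\}}(T)E_t^{\{i\}}(T)$ for a fixed $T$.
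Now apply Theorem~\ref{thm:count}.
\end{proof}

If $k$ is archimedean, then $s^t$ and $\Delta(t)$ make sense for
$t\in\br^r$.

\begin{lem}\label{lem:coefficient}
Let $k$ be archimedean, and let $\pi$ be irreducible and unitary with
$2<p(\pi)<\infty$. There are $j\in I$, $b\in\br^r$, $K$-finite vectors
$v$ and $v'$, and $c,C>0$, such that every interval of length $C$ in
$[0,\infty)$ contains a number $\tau$ with
$$|\langle\pi(s^{b+\tau e_j})v,v'\rangle|\geq c\,e^{-\tau\Delta(e_j)/p(\pi)}.$$
\end{lem}

\begin{proof}
We use the asymptotic expansions of Harish-Chandra and
Casselman--Mili\v{c}i\'c (see \cite{CM} or \cite[Chapter~VIII]{Knapp}).
When all coordinates of $t$ are positive, a $K$-finite coefficient is
given by a unique absolutely convergent series
$$\langle\pi(s^t)v,v'\rangle=\sum_\chi F_\chi(t)e^{\chi(t)}.$$
Here the $F_\chi$ are polynomials of bounded degree, and the exponents
$\chi$ are obtained from a finite set, depending only on $\pi$, by
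subtracting sums of simple roots. All $K$-finite coefficients lie in
$L^p$ if and only if $\operatorname{Re}\chi(e_j)<-\Delta(e_j)/p$ for all
$j$ and all exponents which occur.

So for some $j$, $v$ and $v'$, the largest value of
$\operatorname{Re}\chi(e_j)$ is $-\Delta(e_j)/p(\pi)$. Take $b$ in the
open chamber, and group the terms according to the value of $\chi(e_j)$.
As $\tau\to\infty$,
$$e^{\tau\Delta(e_j)/p(\pi)}\langle\pi(s^{b+\tau e_j})v,v'\rangle
=\sum_\theta F_{\theta,b}(\tau)e^{\sqrt{-1}\,\theta\tau}+o(1),$$
where $\theta$ runs over a finite set of real numbers and the
$F_{\theta,b}$ are polynomials. By uniqueness of the expansion we can
choose $b$ so that they do not all vanish. The coefficient of the highest
power of $\tau$ is then a nonzero almost periodic function, and the lemma
follows.
\end{proof}

We come to our main result.

\begin{thm}\label{thm:main}
Let $G$ be the group of points of a simply connected, absolutely almost
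simple group over a local field $k$ of characteristic zero. Suppose that
it has rank at least three or relative type $A_2$, and let
$\kappa=\kappa(G)$. Let $\e>0$.
\begin{enumerate}
\item[(i)] For each irreducible unitary representation $\pi$ of $G$ there
is $C$ such that every cocompact lattice $\G$ in $G$, of covolume $V$,
satisfies
$$m(\pi,\G)\leq CV^{1-\kappa(1-2/p(\pi))+\e}.$$
\item[(ii)] Let $k$ be non-archimedean, and let $K_1$ be a compact open
subgroup of $G$. There is $C$ such that for every $\G$ and every $p>2$,
$$\sum_{\pi^{K_1}\neq0,\ p(\pi)\geq p}m(\pi,\G)\leq CV^{1-\kappa(1-2/p)+\e}.$$
\end{enumerate}
\end{thm}

\begin{proof}
For $f_1$, $f_2$ and $t$ as in Lemma~\ref{lem:HS} we have
\begin{align}\label{eq:spectral}
\sum_\pi m(\pi,\G)\,\|\pi(f_1)\pi(s^t)\pi(f_2)\|^2\leq CV^{1+\e}e^{-\Delta(t)}.
\end{align}
Taking $t=0$ gives (i) when $p(\pi)=2$. If $p(\pi)=\infty$ then $\pi$ is
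trivial (see \cite{Oh}), and $m(\pi,\G)=1$. So assume that
$2<p(\pi)<\infty$.

Suppose first that $k$ is archimedean, and use the notation of
Lemma~\ref{lem:coefficient}. Since $v$ and $v'$ are $K$-finite, there are
$f_1,f\in C_c^\infty(G)$ with $\pi(f)v=v$ and $\pi(f_1)^*v'=v'$. The case
$t=0$ covers bounded $V$, so let $V$ be large. Choose $\tau$ as in the
lemma with $\kappa\log V-C\leq\tau\Delta(e_j)\leq\kappa\log V$, and put
$t=\lfloor\tau\rfloor e_j$. Let $f_2$ be the left translate of $f$ by the
bounded element $s^{b+\tau e_j-t}$. Then
$\|\pi(f_1)\pi(s^t)\pi(f_2)\|\geq cV^{-\kappa/p(\pi)}$, and (i) follows
from (\ref{eq:spectral}).

Now let $k$ be non-archimedean. It suffices to prove (ii). With $B_0$ as
in (\ref{eq:cartan}), choose a compact open subgroup
$K_2\subset\bigcap_{g\in B_0}gK_1g^{-1}$ which has an Iwahori
factorisation. Let $f$ be the normalised indicator of $K_2$, and put
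$A_j=\pi(f)\pi(s_j)\pi(f)$. By \cite[Lemma~4.1.5]{Cas},
$$\pi(f)\pi(s^t)\pi(f)=A_1^{t_1}\cdots A_r^{t_r}\pi(f)\qquad\textrm{for all $t\geq0$.}$$
Suppose that each $A_j$ has spectral radius less than
$e^{-\Delta(e_j)/p}$. Then (\ref{eq:cartan}) shows that the coefficients
of $K_1$-fixed vectors lie in $L^{p'}$ for some $p'<p$. Hence for each
$\pi$ in the sum there is $j$ such that
$\|\pi(f)\pi(s_j^n)\pi(f)\|\geq e^{-n\Delta(e_j)/p}$ for all $n\geq0$.
For each $j$, apply (\ref{eq:spectral}) with $f_1=f_2=f$ and
$t=\lfloor\kappa\log V/\Delta(e_j)\rfloor e_j$. Adding the $r$
inequalities gives~(ii).
\end{proof}

\begin{cor}\label{cor:betti}
Let $X=G/K$ be an irreducible symmetric space of noncompact type, of rank
at least three or of type $A_2$. Put $\ell_0=\rank G-\rank K$, where both
ranks are those of the complexified Lie algebras. There are $\delta>0$
and $C$, depending only on $X$, such that every closed manifold $M$ with
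universal cover $X$ satisfies
$$b_j(M)\leq C\vol(M)^{1-\delta}\qquad\textrm{whenever $|2j-\dim X|>\ell_0$.}$$
\end{cor}

\begin{proof}
Take $G$ as in Theorem~\ref{thm:main}, with $k=\br$ or $\bc$. Passing to
a cover of bounded degree does not decrease Betti numbers, so we may
assume that $M=\G\backslash G/K$. Matsushima's formula gives
$$b_j(M)=\sum_\pi m(\pi,\G)\dim H^j(\mathfrak{g},K;\pi).$$
Only finitely many $\pi$ have nonzero cohomology, and the tempered ones
have cohomology only when $|2j-\dim X|\leq\ell_0$ (see
\cite[Chapters~III and~VII]{BW}). The others have $p(\pi)>2$ by
\cite{CHH}, and Theorem~\ref{thm:main}(i) applies to each of them.
\end{proof}

\begin{rem}
For $\mathrm{SL}_n$ with $n\geq3$ every index is good, and we have
$m_i=1$ and $n_i=i(n-i)$. So $\kappa=1/(2n-3)$. In particular, consider
any finite quotient of the building of $\mathrm{SL}_3(\bq_l)$ by a
lattice in that group. Theorem~\ref{thm:main}(ii) shows that at most
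$CV^{2/3+2/(3p)+\e}$ of its spherical eigenvalues, counted with
multiplicity, have $p(\pi)\geq p$. The exponents in
Theorem~\ref{thm:main} are explicit, but the constants are not, because
Lemma~\ref{lem:parabolic} is proved by compactness.
\end{rem}

\begin{appendix}

\section{Short Elements of Cocompact Lattices}\label{appendix:1}

Here we prove (\ref{eq:discrete}). The argument is the standard link
between injectivity radii and Lehmer's problem, and we include it for the
reader's convenience.

\begin{lem}
There are $c,C>0$, depending only on $G$, such that
$|\Ad\gamma-1|\geq c(\log V)^{-C}$ for every cocompact lattice $\G$ of
covolume $V$ and every noncentral $\gamma\in\G$.
\end{lem}

\begin{proof}
If $k$ is non-archimedean, the matrices sufficiently close to $1$ form a
torsion free compact group. It meets the discrete group $\Ad\G$
trivially, and so we may take $C=0$.

Let $k$ be archimedean. By Margulis' theorem \cite[Chapter~IX]{Mar}, $\G$
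is arithmetic. So the characteristic polynomial of $\Ad\gamma$ has
coefficients in the ring of integers of a number field $F\subset k$, and
its roots lie on the unit circle at every other archimedean place of~$F$.
Prasad's volume formula gives $[F:\bq]\leq C\log V$ (see \cite{BP} and
\cite[\S3.3]{Bel}). Thus the eigenvalues of $\Ad\gamma$ are algebraic
integers of degree at most $n=d[F:\bq]$.

Since $\G$ is cocompact, $\Ad\gamma$ is semisimple, and so it has an
eigenvalue $z\neq1$. If $z$ is a root of unity then its order is at most
$2n^2$, and $|z-1|\geq n^{-2}$. Otherwise its Mahler measure is at least
$1+c(\log n)^{-3}$, by Dobrowolski's theorem \cite{Dob}. Each conjugate
of $z$ off the unit circle is an eigenvalue of $\Ad\gamma$ or of its
complex conjugate. So $\Ad\gamma$ has an eigenvalue of modulus at least
$1+c(\log n)^{-3}$. In both cases $|\Ad\gamma-1|\geq cn^{-2}$.
\end{proof}

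\end{appendix}

\end{document}
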